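\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{ex}[deff]{Example}
\theoremstyle{plain}
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lem}[deff]{Lemma}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{cor}[deff]{Corollary}

\title{H\"ormander's Multiplier Theorem on Groups of Polynomial Growth\\ without Plancherel Estimates}
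\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\section*{Abstract}
Let $\Lc$ be any sub-Laplacian on a connected Lie group of polynomial growth, with local dimension $Q$ and dimension at infinity $D$. We prove that $m(\Lc)$ is of weak type $(1,1)$ whenever $m$ satisfies H\"ormander's $L^2$ Sobolev condition of order greater than $\max(Q,D)/2$. In this generality the result was known only with $L^\infty$ norms, by a theorem of Alexopoulos; the $L^2$ condition required an estimate of the Plancherel measure of $\Lc$. We obtain the same improvement for the non-homogeneous operators of arbitrary order studied by Calzi and Ricci, and on discrete groups. We also show that the Plancherel estimate fails for a left-invariant Riemannian Laplacian on a stratified group of dimension six. In the proofs, its place is taken by a trace class bound for commutators with characteristic functions of balls.
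\end{small}

\section{Introduction}

We are concerned with the $L^p$ boundedness of $m(\Lc)$ when $\Lc$ is a left-invariant operator on a group of polynomial growth and no dilations are available.

Fix $\psi\in C^\infty_c((1/2,2))$ with $\sum_{j\in\Z}\psi(2^{-j}\,\cdot\,)=1$ on $\R_+=(0,\infty)$, and let $H^\sigma$ be the $L^2$ Sobolev space of order $\sigma$ on the line. H\"ormander's condition of order $\sigma$ reads
\begin{equation}\label{eq:H}
\sup_{\tau>0}\norm{\psi\, m(\tau\,\cdot\,)}_{H^\sigma}<\infty.
\end{equation}
For the Laplacian on $\R^d$, it implies the weak type $(1,1)$ of $m(\Lc)$ when $\sigma>d/2$~\cite{Hormander}. For a homogeneous sub-Laplacian on a stratified group of homogeneous dimension $Q$, it does so when $\sigma>Q/2$~\cite{Christ,MauceriMeda}. Lower thresholds are known on particular stratified groups (cf., for instance,~\cite{Hebisch,MullerStein,MartiniMuller,HanYang}), but they are never below half the topological dimension~\cite{MMN}. For an arbitrary sub-Laplacian on a Lie group of polynomial growth, Alexopoulos~\cite{Alexopoulos} obtained the threshold $\max(Q,D)/2$, where balls of small and large radius $r$ have volume comparable to $r^Q$ and $r^D$, respectively. His theorem, however, has a H\"older norm in place of the norm of $H^\sigma$. For multipliers with an isolated singularity, such as those of the Riesz means, this costs half a derivative, and the resulting conditions are not sharp even on $\R^d$.

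The known way to recover $L^2$ norms goes through the \emph{Plancherel measure} $\beta_\Lc$, for which the $L^2$ norm of the kernel of $m(\Lc)$ equals $\norm{m}_{L^2(\beta_\Lc)}$. One asks that $\beta_\Lc$ have a density which is bounded, after normalization, on every dyadic interval. For homogeneous operators this follows by scaling. Sikora~\cite{Sikora} proved it for quasi-homogeneous sub-Laplacians and improved Alexopoulos' theorem accordingly. On compact spaces it is replaced by estimates of spectral clusters~\cite{SeegerSogge,CowlingSikora}. Such `Plancherel estimates' are the main hypothesis of the general theory of Duong, Ouhabaz and Sikora~\cite{DOS}; see also~\cite{Martini3}.

Calzi and Ricci~\cite{CR} studied the images of Rockland operators in arbitrary simply connected quotients of a graded group. This class contains all sub-Laplacians on simply connected nilpotent groups. Their multiplier theorem~\cite[Theorem 5.15]{CR} has an unconditional form with $L^\infty$ norms, and a form with $L^2$ norms which assumes a bound on the density of $\beta_\Lc$. They verified the bound for quasi-homogeneous sums of even powers~\cite[Theorem 6.4]{CR}. Two questions remained: whether the bound holds for every sub-Laplacian on a simply connected nilpotent group, and whether it is needed for H\"ormander's theorem. We answer both in the negative.

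\medskip

The paper has three parts, which follow the preliminaries of Section~\ref{sec:2}. In the first (Section~\ref{sec:3}) we prove that, for $m$ supported in a fixed compact set, the kernel $\Kc_\Lc(m)$ of $m(\Lc)$ satisfies
\begin{equation}\label{eq:main}
\norm{(1+\abs{\,\cdot\,})^\alpha\,\Kc_\Lc(m)}_2\leq C\norm{m}_{H^\sigma}\qquad\text{for }\sigma>\max(\alpha,1/2),
\end{equation}
with no assumption on $\beta_\Lc$ (Theorem~\ref{teo:weighted}). This estimate is usually obtained by interpolation from the Plancherel estimate, which is the case $\alpha=\sigma=0$. We start instead at $\alpha=1/2$.

Operators with constant coefficients suggest why this is possible. If $\Lc$ has symbol $p$, the density of $\beta_\Lc$ is large only because of the region where $\nabla p$ is small. Those frequencies propagate slowly, so they contribute to the kernel only where the weight is small. On a general group we argue without symbols. Let $P$ be the multiplication by the characteristic function of a ball. The commutator $[e^{-\Lc},P]$ behaves like an operator of finite rank, the rank being the area of the boundary. This is enough to bound the Hilbert--Schmidt norm of $[m(\Lc),P]$ by a Sobolev norm of $m$ of order close to $1/2$, whatever the spectral measure is. By translation invariance, that Hilbert--Schmidt norm controls the tail of the kernel.

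The tools come from perturbation theory. Lemma~\ref{lem:comm} is an elementary relative of the estimates of Peller~\cite{Peller} and Sobolev~\cite{Sobolev} for functions of self-adjoint operators. Schatten classes of exponent less than $1$ were used in a similar spirit, for the spectral shift function, by Combes, Hislop and Nakamura~\cite{CHN}. To our knowledge, these ideas have not been applied to multiplier theorems before.

In the second part (Section~\ref{sec:4}) we deduce that \emph{for every sub-Laplacian on every connected Lie group of polynomial growth, condition~\eqref{eq:H} with $\sigma>\max(Q,D)/2$ implies the weak type $(1,1)$ of $m(\Lc)$} (Theorem~\ref{teo:sub}). The Riesz means are then bounded on $L^1$ above the order $(\max(Q,D)-1)/2$. Both results are sharp when $\Lc$ is elliptic and $D\leq\dim G$, as happens on motion groups and on the Mautner group. We also remove the hypothesis on the density from the theorem of Calzi and Ricci (Theorem~\ref{teo:CR}), and we treat discrete groups (Corollary~\ref{cor:discrete}).

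In the third part (Section~\ref{sec:5}) we construct a left-invariant Riemannian Laplacian on a stratified group of dimension $6$ whose Plancherel measure has at least logarithmic singularities at a sequence of points tending to infinity (Theorem~\ref{teo:vanhove}). Thus the results of the second part cannot be reached through a bound on the density, even on stratified groups.

\section{General Setting}\label{sec:2}

This section lists the properties of $\Lc$ that will be used, and checks them in the two main examples.

\subsection{Admissible Operators}

Let $G$ be a unimodular, second countable, locally compact group, with convolution $(f*g)(x)=\int f(y)g(y^{-1}x)\,\dd y$. A \emph{length function} is a continuous map $\rho\colon G\to[0,\infty)$ which vanishes only at $e$, satisfies $\rho(x^{-1})=\rho(x)$ and $\rho(xy)\leq\rho(x)+\rho(y)$, and has relatively compact balls $B_\rho(r)=\{\rho<r\}$. We denote by $\nu_\rho$ the Haar measure for which $B_\rho(1)$ has measure $1$, and we put $V_\rho(r)=\nu_\rho(B_\rho(r))$.

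\begin{deff}\label{def:adm}
Let $\rho$ be a length function and $\Lc$ a positive self-adjoint operator on $L^2(G)$. The triple $(G,\rho,\Lc)$ is \emph{admissible}, with constants $C_k\geq1$ ($k\in\N$), if
\begin{itemize}
\item $V_\rho(2r)\leq C_0V_\rho(r)$ for every $r\geq1$;
\item for every $k\geq1$ one has $e^{-\Lc/k}f=f*h_{1/k}$, where $\norm{e^\rho h_{1/k}}_1\leq C_k$ and $\norm{e^\rho h_{1/k}}_2\leq C_k$.
\end{itemize}
Here kernels and norms refer to $\nu_\rho$.
\end{deff}

In this situation every function of $\Lc$ commutes with left translations. If $m$ is a bounded Borel function with compact support and $m_1(\lambda)=e^\lambda m(\lambda)$, then $m(\Lc)f=f*\Kc_\Lc(m)$ for $f\in L^1\cap L^2$, where $\Kc_\Lc(m)=m_1(\Lc)h_1\in L^2(G)$. The Plancherel measure is defined by $\norm{\Kc_\Lc(m)}_2^2=\int\abs{m}^2\,\dd\beta_\Lc$. Notice that $L^1$ norms of kernels do not depend on the normalization of the Haar measure.

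\begin{deff}\label{def:scales}
Let $\delta>0$, and let $\abs{\,\cdot\,}$ and $\rho_\tau$ ($\tau>0$) be length functions. Fix a Haar measure and let $V(r)$ be the measure of $\{\abs{x}<r\}$. We say that $\Lc$ is \emph{admissible at every scale} if, for some $C>0$,
\begin{enumerate}
\item[(a)] $V(2r)\leq CV(r)$ for every $r>0$;
\item[(b)] the kernel of $e^{-t\Lc}$ satisfies $\abs{h_t(x)}\leq C\,V(t^{1/\delta})^{-1}e^{-\abs{x}/t^{1/\delta}}$ for every $t>0$;
\item[(c)] $\rho_\tau\geq\tau^{1/\delta}\abs{\,\cdot\,}$, and the triples $(G,\rho_\tau,\Lc/\tau)$ are admissible with constants independent of $\tau$.
\end{enumerate}
\end{deff}

\begin{ex}\label{ex:sub}
Let $G$ be a connected Lie group of polynomial growth and of positive dimension. Let $\Lc=-\sum_jX_j^2$, where the left-invariant vector fields $X_j$ generate the Lie algebra, and let $\abs{x}$ be the associated control distance from $e$. There are integers $Q\geq1$ and $D\geq0$ such that $V(r)\asymp r^Q$ for $r\leq1$ and $V(r)\asymp r^D$ for $r\geq1$. Moreover $h_t(x)\leq CV(t^{1/2})^{-1}e^{-\abs{x}^2/Ct}$ for every $t>0$ (cf.~\cite{VSC}). Hence $\Lc$ is admissible at every scale, with $\delta=2$ and $\rho_\tau=\tau^{1/2}\abs{\,\cdot\,}$. For $r\geq1$,
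\begin{equation}\label{eq:volsub}
V_{\rho_\tau}(r)\leq C\begin{cases}
r^D&\text{if }\tau\leq1,\\
r^Q&\text{if }\tau\geq1\text{ and }D\leq Q,\\
r^Q+\tau^{(Q-D)/2}r^D&\text{if }\tau\geq1\text{ and }D>Q.
\end{cases}
\end{equation}
\end{ex}

\subsection{Quotients of Rockland Operators}\label{sec:CR}

We recall the framework of~\cite{CR}. Let $\widetilde\Lc$ be a positive Rockland operator of degree $\delta$ on a graded group $\widetilde G$, and let $\mathfrak i$ be a proper ideal of its Lie algebra. For $s\in\R_+$, let $G_s$ be the quotient of $\widetilde G$ by the normal subgroup with Lie algebra $s^{-1}\cdot\mathfrak i$. The limits of these ideals as $s\to0$ and $s\to\infty$ define the local and global contractions $G_0$ and $G_\infty$. For $s\in[0,\infty]$, let $\pi_s\colon\widetilde G\to G_s$ be the projection, $\Lc_s=\dd\pi_s(\widetilde\Lc)$, and $D_s$ the degree of growth of $G_s$. We need the following facts from~\cite[Section 2.3]{CR}.

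The group $\widetilde G$ carries two length functions $\abs{\,\cdot\,}\leq\abs{\,\cdot\,}_*$, which have the same unit ball and agree on it. The first is a homogeneous norm, and the second is comparable with a word length at infinity. Taking infima over the fibres of $\pi_s$ gives length functions $\abs{\,\cdot\,}_s\leq\abs{\,\cdot\,}_{s,*}$ on $G_s$. Dilation by $r>0$ induces an isomorphism of $G_{rs}$ onto $G_s$, which carries $\Lc_{rs}$ to $r^\delta\Lc_s$ and satisfies $\abs{r\cdot x}_s=r\abs{x}_{rs}$. Finally, by~\cite[Proposition 2.15]{CR} there are integers $N_0,N_\infty$ such that, for $r\geq1$,
\begin{equation}\label{eq:volCR}
V_{\abs{\,\cdot\,}_{s,*}}(r)\leq C\begin{cases}
r^{D_0}+s^{N_0}r^{D_1}&\text{if }s\in[0,1],\\
r^{D_\infty}+s^{-N_\infty}r^{D_1}&\text{if }s\in[1,\infty].
\end{cases}
\end{equation}

\begin{prop}\label{prop:CR}
The operator $\Lc_s$ is admissible at every scale, with constants independent of $s\in[0,\infty]$, with respect to $\abs{\,\cdot\,}_s$ and $\rho_\tau(x)=\abs{\tau^{1/\delta}\cdot x}_{\tau^{-1/\delta}s,*}$.
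\end{prop}

\begin{proof}
{\bf1.} Both length functions on $\widetilde G$ are doubling. So each ball of radius $2r$ is covered by a bounded number of left translates of the ball of radius $r$. The maps $\pi_s$ send balls onto balls, hence $\abs{\,\cdot\,}_s$ and $\abs{\,\cdot\,}_{s,*}$ are doubling, uniformly in $s$.

{\bf2.} The heat kernel of $\widetilde\Lc$ satisfies $\abs{\widetilde h_t}\leq C_te^{-3\abs{\,\cdot\,}_*}$ for each $t>0$, by~\cite[Theorem 2.3 (e)]{Martini2}. Its push-forward under $\pi_s$ is the heat kernel $h_{s,t}$ of $\Lc_s$. By Lemma~\ref{lem:push}, $\abs{h_{s,t}}\leq C'_te^{-2\abs{\,\cdot\,}_{s,*}}$ with $C'_t$ independent of $s$. Together with~{\bf1}, this shows that the triples $(G_s,\abs{\,\cdot\,}_{s,*},\Lc_s)$ are uniformly admissible.

{\bf3.} Put $s'=\tau^{-1/\delta}s$. Dilation identifies $(G_s,\rho_\tau,\Lc_s/\tau)$ with $(G_{s'},\abs{\,\cdot\,}_{s',*},\Lc_{s'})$. This gives~(c), and it turns the bound on $h_{s',1}$ into~(b) with $t=1/\tau$.
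\end{proof}

\section{Weighted Estimates of the Kernels}\label{sec:3}

Throughout this section $(G,\rho,\Lc)$ is an admissible triple, and we write $B(r)$ and $V(r)$ for $B_\rho(r)$ and $V_\rho(r)$. We put $A=e^{-\Lc}$, and we let $P_r$ be the operator of multiplication by the characteristic function of $B(r)$.

For $p>0$, we denote by $\norm{S}_{\Sf_p}$ the $\ell^p$ quasi-norm of the sequence of singular values of an operator $S$, and by $\norm{S}$ its operator norm. We shall use H\"older's inequality for these quasi-norms, which holds for all positive exponents (cf.~\cite{Simon}), and the inequality $\norm{S}_{\Sf_q}^q\leq\norm{S}^{q-p}\norm{S}_{\Sf_p}^p$ for $p\leq q$.

\subsection{Commutators}

The first lemma holds in any separable Hilbert space.

\begin{lem}\label{lem:comm}
Let $S$ be a bounded self-adjoint operator and $P$ an orthogonal projection. Let $p\in(0,1]$, and assume that $N=\norm{[S,P]}_{\Sf_p}^p$ is finite. If $T\geq1$ and the Fourier transform of $\Phi\in L^2(\R)$ is supported in $[-T,T]$, then
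\[
\norm{[\Phi(S),P]}_{\Sf_2}^2\leq 2e^2\,N\,T^{1+p}\norm{\Phi}_2^2.
\]
\end{lem}

Notice that the norm of $\Phi$ refers to Lebesgue measure, although nothing is assumed about the spectral measure of $S$.

\begin{proof}
{\bf1.} Take $z$ with $\abs{\operatorname{Im}z}=1/T$, and put $R_z=(S-z)^{-1}$. Then $\norm{[R_z,P]}\leq2T$. Since $[R_z,P]=-R_z[S,P]R_z$, we also have $\norm{[R_z,P]}_{\Sf_p}^p\leq T^{2p}N$. Therefore
\[
\norm{[R_z,P]}_{\Sf_1}\leq(2T)^{1-p}\,T^{2p}N\leq2NT^{1+p}.
\]
Consider the Poisson kernel
\[
\varphi(\lambda)=\frac1{2\pi i}\left(\frac1{\lambda-i/T}-\frac1{\lambda+i/T}\right),
\]
which is positive and has Fourier transform $e^{-\abs{\xi}/T}$. The operators $W_u=[\varphi(S-u),P]$, $u\in\R$, depend continuously on $u$ in the trace norm, and $\norm{W_u}_{\Sf_1}\leq NT^{1+p}$.

{\bf2.} For $g\in L^1(\R)\cap L^\infty(\R)$ we have
\[
W(g)\coloneqq\int g(u)W_u\,\dd u=[(g*\varphi)(S),P],
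\]
so that $\norm{W(g)}\leq2\norm{g}_\infty$. Hence, for every $u$,
\[
\int\abs{\Tr(W_uW_v^*)}\,\dd v=\sup_{\norm{g}_\infty\leq1}\abs{\Tr(W_uW(g)^*)}\leq2NT^{1+p}.
\]
The integrand is symmetric in $u$ and $v$. By Schur's test,
\[
\norm{[(g*\varphi)(S),P]}_{\Sf_2}^2=\iint g(u)\overline{g(v)}\Tr(W_uW_v^*)\,\dd u\,\dd v\leq2NT^{1+p}\norm{g}_2^2.
\]
Convolution with $\varphi$ is bounded from $L^2$ into $L^\infty$, so the inequality extends to all $g\in L^2(\R)$. It remains to choose $\widehat g(\xi)=e^{\abs{\xi}/T}\widehat\Phi(\xi)$, for which $g*\varphi=\Phi$ and $\norm{g}_2\leq e\norm{\Phi}_2$.
\end{proof}

We next show that, for suitable radii, the quantity $N$ associated with $A$ and $P_r$ has the size of the boundary of the ball.

\begin{prop}\label{prop:boundary}
Let $k\geq2$ be an integer and $p=2/k$. For every $R\geq1$ there is $r\in[R,2R]$ such that
\[
\norm{[A,P_r]}_{\Sf_p}^p\leq C\,\frac{V(R)}{R},
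\]
where $C$ depends only on $k$, $C_0$ and $C_k$.
\end{prop}

\begin{proof}
{\bf1.} Fix $r>0$, and write $P=P_r$ and $\omega=\rho-r$. For $j=0,\dots,k$, define
\[
w_j=\begin{cases}e^{j\omega/k}&\text{where }\omega\geq0,\\ e^{(k-j)\omega/k}&\text{where }\omega<0.\end{cases}
\]
Then $w_0=1$ outside $B(r)$, $w_k=1$ on $B(r)$, and $w_{j-1}/w_j=e^{-\abs{\omega}/k}$. Moreover $\log w_j$ is a $1$-Lipschitz function of $\rho$, so that $w_j(x)/w_j(y)\leq e^{\rho(y^{-1}x)}$.

For $j=1,\dots,k$, let $S_j$ be the operator with integral kernel $w_{j-1}(x)\,h_{1/k}(y^{-1}x)\,w_j(y)^{-1}$. This kernel is bounded in modulus by $e^{-\abs{\omega(x)}/k}\abs{(e^\rho h_{1/k})(y^{-1}x)}$, whence
\[
\norm{S_j}_{\Sf_2}^2\leq C_k^2\,I(r),\qquad\text{where }I(r)=\int_Ge^{-2\abs{\rho(x)-r}/k}\,\dd x.
\]
The kernel $h_1$ is the $k$-th convolution power of $h_{1/k}$. The intermediate weights cancel when the kernels of the $S_j$ are composed, so that
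\[
(I-P)AP=(I-P)S_1\cdots S_kP.
\]
By H\"older's inequality, $\norm{(I-P)AP}_{\Sf_p}^p\leq C_k^2I(r)$. Now $[A,P]=(I-P)AP-PA(I-P)$ is off-diagonal with respect to $P$, and its two blocks have the same singular values. Therefore $\norm{[A,P]}_{\Sf_p}^p\leq2C_k^2I(r)$.

{\bf2.} By Tonelli's theorem and the doubling property,
\[
\int_R^{2R}I(r)\,\dd r\leq k\int_G\min\big(1,e^{-2(\rho(x)-2R)/k}\big)\,\dd x\leq kV(4R)+k\sum_{j\geq2}e^{-2^j/k}V(2^{j+1}R)\leq CV(R).
\]
Hence $I(r)\leq CV(R)/R$ for some $r\in[R,2R]$.
\end{proof}

\subsection{The Main Estimate}

\begin{teo}\label{teo:weighted}
Take $\alpha\geq0$ and $\sigma>\max(\alpha,1/2)$. Then
\[
\norm{(1+\rho)^\alpha\,\Kc_\Lc(m)}_2\leq C\norm{m}_{H^\sigma}
\]
for every $m\in H^\sigma$ supported in $[-2,2]$. The constant $C$ depends only on $\alpha$, $\sigma$ and the constants of Definition~\ref{def:adm}.
\end{teo}

The theorem is false for $\sigma<\alpha$, already on $G=\R$. It is false for $\sigma\leq1/2$ whenever $\Lc$ has an eigenvalue in $[0,2)$. It should be compared with~\cite[Lemma 4.3]{DOS} and~\cite[Proposition 5.14]{CR}, where $H^\sigma$ is reached only under a Plancherel estimate.

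\begin{proof}
Increasing $\alpha$ if necessary, we may assume that $1/2<\alpha<\sigma$. Fix an integer $k\geq2$ such that $p=2/k$ satisfies $\alpha+p/2<\sigma$.

{\bf1.} Put $\Phi(u)=m(-\log u)/u$ for $u>0$, and $\Phi(u)=0$ otherwise. Then $\norm{\Phi}_{H^\sigma}\leq C\norm{m}_{H^\sigma}$ and $m(\Lc)=\Phi(A)A$. Let $\widehat\Phi_0$ be the restriction of $\widehat\Phi$ to $\{\abs{\xi}\leq1\}$ and, for $j\geq1$, let $\widehat\Phi_j$ be its restriction to $\{2^{j-1}<\abs{\xi}\leq2^j\}$. Then
\[
\norm{\Phi_j}_2\leq C2^{-j\sigma}\norm{m}_{H^\sigma},\qquad\norm{\Phi_j}_\infty\leq2^{j/2}\norm{\Phi_j}_2,
\]
so that $\sum_j\Phi_j$ converges uniformly to $\Phi$. The operator $\Phi_j(A)A$ has convolution kernel $K_j=\Phi_j(A)h_1$, and $\Kc_\Lc(m)=\sum_jK_j$ in $L^2(G)$. It will therefore suffice to prove that, with $T=2^j$,
\begin{equation}\label{eq:goal}
\int_G(1+\rho)^{2\alpha}\abs{K_j}^2\leq C\,T^{2\alpha+p}\norm{\Phi_j}_2^2.
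\end{equation}
The ball $B(4)$ is harmless, since $\norm{K_j}_2^2\leq C_1^2\,T\norm{\Phi_j}_2^2$ and $2\alpha>1$.

{\bf2.} Take $R\geq1$. Let $r\in[R,2R]$ be given by Proposition~\ref{prop:boundary}, and put $P=P_r$ and $N=\norm{[A,P]}_{\Sf_p}^p$. Since $\norm{A}\leq1$, we have $\norm{[A,P]}_{\Sf_2}^2\leq4N$. The identity
\[
[\Phi_j(A)A,P]=[\Phi_j(A),P]\,A+\Phi_j(A)\,[A,P]
\]
and Lemma~\ref{lem:comm} then give
\[
\norm{[\Phi_j(A)A,P]}_{\Sf_2}^2\leq C\,N\,T^{1+p}\norm{\Phi_j}_2^2\leq C\,\frac{V(R)}R\,T^{1+p}\norm{\Phi_j}_2^2.
\]
On the other hand, if $\rho(y)<r$ and $\rho(z)\geq2r$, then $\rho(yz)>r$. Hence
\[
\norm{[\Phi_j(A)A,P]}_{\Sf_2}^2\geq\int_{B(r)}\int_{G\setminus B(r)}\abs{K_j(y^{-1}x)}^2\,\dd x\,\dd y\geq V(R)\int_{\rho\geq4R}\abs{K_j}^2.
\]
The volumes cancel, and we obtain
\[
\int_{\rho\geq4R}\abs{K_j}^2\leq C\,\frac{T^{1+p}}R\norm{\Phi_j}_2^2.
\]
Summing over $R=1,2,4,\dots$ up to $C_1T$, we find that
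\[
\int_{4\leq\rho<4C_1T}(1+\rho)^{2\alpha}\abs{K_j}^2\leq C\,T^{1+p}\norm{\Phi_j}_2^2\sum_RR^{2\alpha-1}\leq C\,T^{2\alpha+p}\norm{\Phi_j}_2^2.
\]

{\bf3.} The remaining region is treated in the usual way (cf., for instance,~\cite{Christ}). By Young's inequality and the subadditivity of $\rho$, we have $\norm{e^\rho A^lh_1}_2\leq C_1^{l+1}$ for every $l\in\N$. Hence $\norm{e^\rho e^{i\xi A}h_1}_2\leq C_1e^{C_1\abs{\xi}}$ for $\xi\in\R$. Fourier inversion gives
\[
\norm{e^\rho K_j}_2\leq C_1e^{C_1T}\,T^{1/2}\norm{\Phi_j}_2.
\]
Where $\rho\geq4C_1T$ we have $(1+\rho)^{2\alpha}\leq Ce^{\rho}\leq Ce^{-4C_1T}e^{2\rho}$. So this region contributes at most $Ce^{-2C_1T}T\norm{\Phi_j}_2^2$ to~\eqref{eq:goal}, and the proof is complete.
\end{proof}

\begin{cor}\label{cor:L1}
Let $E$ be a finite subset of $[1,\infty)$. Assume that $V(r)\leq\sum_{n\in E}a_n^2r^n$ for every $r\geq1$, where $a_n\geq0$. Then, for every $\eps>0$ and every $m$ supported in $[-2,2]$,
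\[
\norm{(1+\rho)^\eps\,\Kc_\Lc(m)}_1\leq C\sum_{n\in E}a_n\norm{m}_{H^{n/2+3\eps}},
\]
where $C$ depends only on $E$, $\eps$ and the constants of Definition~\ref{def:adm}.
\end{cor}

\begin{proof}
Put $K=\Kc_\Lc(m)$, $U_0=B(1)$, and $U_l=B(2^l)\setminus B(2^{l-1})$ for $l\geq1$. By the Cauchy--Schwarz inequality,
\[
\int_{U_l}(1+\rho)^\eps\abs{K}\leq C\sum_{n\in E}a_n2^{l(n/2+\eps)}\norm{K}_{L^2(U_l)}\leq C2^{-l\eps}\sum_{n\in E}a_n\norm{(1+\rho)^{n/2+2\eps}K}_2.
\]
Sum over $l$ and apply Theorem~\ref{teo:weighted}.
\end{proof}

\section{Multiplier Theorems}\label{sec:4}

We now add the dyadic pieces of a multiplier. Since $\beta_\Lc$ may have atoms, multipliers will be defined everywhere on $[0,\infty)$ and assumed to be continuous on $\R_+$. We write $m_\tau=\psi\,m(\tau\,\cdot\,)$.

We shall use the following case of a theorem of Duong and McIntosh~\cite[Theorem 1]{DM}. Assume that~(a) of Definition~\ref{def:scales} holds, and let $(k_t)_{t>0}$ be functions satisfying the bound in~(b). If $K\in L^1(G)$ and
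\begin{equation}\label{eq:DM}
\norm{f*K}_2\leq M\norm{f}_2\quad(f\in L^2(G)),\qquad\int_{\abs{x}\geq t^{1/\delta}}\abs{K-k_t*K}\leq M\quad(t>0),
\end{equation}
then $f\mapsto f*K$ is of weak type $(1,1)$ with constant $CM$. Here $C$ depends only on $\delta$ and on the constants in~(a) and~(b).

\subsection{A General Criterion}

\begin{teo}\label{teo:general}
Let $\Lc$ be admissible at every scale, and let $E$ be a finite subset of $[1,\infty)$. Assume that $V_{\rho_\tau}(r)\leq\sum_{n\in E}a_n(\tau)^2r^n$ for all $r\geq1$ and $\tau>0$, where $a_n(\tau)\geq0$. Take $\eta>0$, and let $m$ be a multiplier such that
\[
M\coloneqq\abs{m(0)}+\sup_{\tau>0}\sum_{n\in E}a_n(\tau)\norm{m_\tau}_{H^{n/2+\eta}}<\infty.
\]
Then $m(\Lc)$ is of weak type $(1,1)$ and bounded on $L^p(G)$ for $1<p<\infty$. The norms are at most $CM$ and $C_pM$, where the constants depend only on $E$, $\eta$, $p$ and the constants of Definition~\ref{def:scales}.
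\end{teo}

\begin{proof}
{\bf1.} We have $\sum_na_n(\tau)\geq1$, because $V_{\rho_\tau}(1)=1$, and $m(\tau)=m_\tau(1)$. By the Sobolev embedding, $\norm{m}_\infty\leq CM$. The spectral projection on $\{0\}$ is the strong limit of $e^{-t\Lc}$ as $t\to\infty$, so it is bounded on $L^1$ by~(a) and~(b). We may therefore assume that $m(0)=0$.

{\bf2.} Let $K^\tau$ be the kernel of $m_\tau(\Lc/\tau)$, which is integrable by Corollary~\ref{cor:L1}. Then $K^\tau-h_t*K^\tau$ is the kernel of $(g_{t\tau}m_\tau)(\Lc/\tau)$, where $g_\theta(\lambda)=1-e^{-\theta\lambda}$. On $[1/2,2]$, the function $g_\theta$ and each of its derivatives are $O(\min(1,\theta))$. Corollary~\ref{cor:L1} with $\eps=\eta/3$, together with the inequality $\rho_\tau\geq\tau^{1/\delta}\abs{\,\cdot\,}$, gives
\[
\int_{\abs{x}\geq t^{1/\delta}}\abs{K^\tau-h_t*K^\tau}\leq CM\min(1,t\tau)\big(1+(t\tau)^{1/\delta}\big)^{-\eps}.
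\]
The sum of the right-hand side over $\tau\in2^\Z$ is at most $CM$, uniformly in $t$. So the partial sums $\sum_{\abs{j}\leq J}K^{2^j}$ satisfy~\eqref{eq:DM} with $k_t=h_t$ and with constant $CM$. The corresponding operators converge strongly on $L^2$ to $m(\Lc)$, which is therefore of weak type $(1,1)$. Interpolation and duality give the $L^p$ bounds.
\end{proof}

\subsection{Sub-Laplacians}

\begin{teo}\label{teo:sub}
Let $\Lc$ be a sub-Laplacian on a connected Lie group of polynomial growth, and let $Q$ and $D$ be as in Example~\ref{ex:sub}. If $m$ satisfies~\eqref{eq:H} for some $\sigma>\max(Q,D)/2$, then $m(\Lc)$ is of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$.

More precisely, it suffices that, for some $\sigma_0>Q/2$ and $\sigma_\infty>\max(D,1)/2$,
\[
\sup_{\tau\leq1}\norm{m_\tau}_{H^{\sigma_\infty}}+\sup_{\tau\geq1}\norm{m_\tau}_{H^{\sigma_0}}+\sup_{\tau\geq1}\tau^{(Q-D)/4}\norm{m_\tau}_{H^{\sigma_\infty}}<\infty,
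\]
where the last term is to be omitted if $D\leq Q$.
\end{teo}

\begin{proof}
Apply Theorem~\ref{teo:general}, using~\eqref{eq:volsub}.
\end{proof}

This contains the theorem of~\cite{Alexopoulos}, and it extends that of~\cite{Sikora} from quasi-homogeneous sub-Laplacians on homogeneous groups to all sub-Laplacians on all groups of polynomial growth. On compact groups it needs no estimate of spectral clusters.

\begin{cor}\label{cor:riesz}
In the situation of Theorem~\ref{teo:sub}, the Riesz means $(1-\Lc/\tau)_+^a$ are bounded on $L^1$, uniformly for $\tau>0$, whenever $a>(\max(Q,D)-1)/2$.
\end{cor}

\begin{proof}
Take $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[0,1]$. The function $\chi(\lambda)(1-\lambda)_+^a$ belongs to $H^\sigma$ for $\sigma<a+1/2$. Apply Corollary~\ref{cor:L1} to $(G,\rho_\tau,\Lc/\tau)$, with $E=\{\max(Q,D)\}$.
\end{proof}

With H\"older norms one only reaches $a>\max(Q,D)/2$. If $\Lc$ is elliptic and $D\leq d=\dim G$, our thresholds are the Euclidean ones, $d/2$ and $(d-1)/2$, and they cannot be lowered, by transplantation~\cite{KST}. This applies to every left-invariant Laplacian on $\R^n\rtimes H$, where $H$ is a connected Lie group, compact or abelian, acting by rotations.

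Translation invariance cannot be dropped. The harmonic oscillator on $\R$ has Gaussian heat kernel bounds, but its Riesz means of order less than $1/6$ are not uniformly bounded on $L^1$~\cite{Thangavelu}.

\subsection{Operators of Higher Order and Discrete Groups}

We return to the notation of Section~\ref{sec:CR}.

\begin{teo}\label{teo:CR}
Take $\eta>0$. For $s\in[0,\infty]$, define
\[
\begin{split}
\norm{m}_{\eta,s}&=\abs{m(0)}+\sup_{\tau>s^\delta}\Big(\norm{m_\tau}_{H^{D_0/2+\eta}}+(\tau/s^\delta)^{-\frac{N_0}{2\delta}}\norm{m_\tau}_{H^{D_1/2+\eta}}\Big)\\
&\qquad+\sup_{0<\tau\leq s^\delta}\Big(\norm{m_\tau}_{H^{D_\infty/2+\eta}}+(\tau/s^\delta)^{\frac{N_\infty}{2\delta}}\norm{m_\tau}_{H^{D_1/2+\eta}}\Big).
\end{split}
\]
Then $m(\Lc_s)$ is of weak type $(1,1)$ and bounded on $L^p(G_s)$ for $1<p<\infty$. The norms are at most $C\norm{m}_{\eta,s}$ and $C_p\norm{m}_{\eta,s}$, with constants independent of $s$ and $m$.
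\end{teo}

This is the norm of the unconditional statement of~\cite[Theorem 5.15]{CR}, with the spaces $B^\sigma_{\infty,\infty}$ replaced by $H^\sigma$.\footnote{In the conditional statement of~\cite{CR} the exponents are printed as $N_0/\delta$ and $N_\infty/\delta$. We use those of the unconditional statement, which are the ones given by~\eqref{eq:volCR}.} No assumption is made on $\beta_{\Lc_1}$.

\begin{proof}
Apply Theorem~\ref{teo:general}, using Proposition~\ref{prop:CR}, and~\eqref{eq:volCR} with $\tau^{-1/\delta}s$ in place of $s$.
\end{proof}

The last application improves in the same way the theorem of~\cite{Alexopoulos2}.

\begin{cor}\label{cor:discrete}
Let $G$ be a finitely generated group of polynomial growth of degree $D\geq1$. Let $\mu$ be a symmetric probability measure whose support is finite and generates $G$, and put $\Lc f=f-f*\mu$. If $m$ satisfies~\eqref{eq:H} for some $\sigma>D/2$, then $m(\Lc)$ is of weak type $(1,1)$ and bounded on $\ell^p(G)$ for $1<p<\infty$.
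\end{cor}

\begin{proof}
Let $\abs{\,\cdot\,}$ be a word length. By~\cite{HSC}, $\mu^{*n}(x)\leq C(1+n)^{-D/2}e^{-\abs{x}^2/C(1+n)}$ for $n\in\N$. Since $h_t=e^{-t}\sum_nt^n\mu^{*n}/n!$, it follows that for all $c,t_0>0$ there is $C'>0$ such that $h_t(x)\leq C't^{-D/2}e^{-c\abs{x}/t^{1/2}}$ for $t\geq t_0$. So the triples $(G,\tau^{1/2}\abs{\,\cdot\,},\Lc/\tau)$ are uniformly admissible for $\tau\leq4$, with volume at most $Cr^D$. For $\tau>4$ we have $m_\tau(\Lc/\tau)=0$, because $\norm{\Lc}\leq2$. The proof of Theorem~\ref{teo:general} now applies, if in~\eqref{eq:DM} we take $k_t=h_t$ for $t\geq1$ and $k_t=\delta_e$ for $t<1$.
\end{proof}

\section{Failure of the Plancherel Estimate}\label{sec:5}

The Plancherel measure has no bounded density when $G$ is compact, for trivial reasons. We show here that the same may happen for a Laplacian on a stratified group.

Let $G$ be the simply connected group whose Lie algebra has a basis $X_1,X_2,Y,T_1,T_2,Z$, with non-zero brackets
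\[
[X_1,X_2]=Y,\qquad[X_j,Y]=T_j,\qquad[X_j,T_j]=Z\qquad(j=1,2).
\]
It is stratified of step $4$. For $\kappa>0$, the operator
\[
\Lc=-X_1^2-X_2^2-\kappa^2(Y-Z)^2-\kappa^{-2}(T_1^2+T_2^2+Z^2)
\]
is the Laplacian of a left-invariant Riemannian metric. It belongs to the class of Section~\ref{sec:CR}, with $\widetilde G$ a free nilpotent group on six generators.

\begin{teo}\label{teo:vanhove}
If $\kappa$ is large enough, there is a sequence $\lambda_\ell\to+\infty$ such that, for every $\ell$,
\[
\liminf_{\eps\to0^+}\frac{\beta_\Lc([\lambda_\ell-\eps,\lambda_\ell+\eps])}{\eps\log(1/\eps)}>0.
\]
In particular, $\beta_\Lc$ does not have a locally bounded density on any half-line $(\lambda,\infty)$.
\end{teo}

Thus the hypothesis of the last assertion of~\cite[Theorem 5.15]{CR} is not satisfied by $\Lc$, and the asymptotics of~\cite{Sikora} and~\cite[Theorem 6.4]{CR} do not extend to all sub-Laplacians on homogeneous groups. We do not know whether $\beta_\Lc$ is absolutely continuous for every sub-Laplacian on a simply connected nilpotent group.

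The singularities come from saddle points of an eigenvalue, as in van Hove's analysis of crystals~\cite{VanHove}. The eigenvalue belongs to a magnetic Schr\"odinger operator with a ring-shaped well, a standard source of non-monotone dependence on the field (cf.~\cite{FPS}). Heuristically, the saddle corresponds to a closed geodesic of $G$. That simply connected nilpotent groups may have closed geodesics was shown by Wheeler~\cite{Wheeler}; the proof below does not use this.

\begin{proof}
{\bf1.} For $\mu\neq0$ and $\nu\in\R$, define a unitary representation $\pi_{\mu,\nu}$ on $L^2(\R^2)$ by
\[
\dd\pi_{\mu,\nu}(X_j)=\partial_j+i\Theta_j,\quad\dd\pi_{\mu,\nu}(Y)=i\Big(\nu+\frac\mu2\abs{x}^2\Big),\quad\dd\pi_{\mu,\nu}(T_j)=i\mu x_j,\quad\dd\pi_{\mu,\nu}(Z)=i\mu,
\]
where $\Theta=(\nu/2+\mu\abs{x}^2/8)(-x_2,x_1)$. It is induced by a character of the abelian normal subgroup spanned by $Y,T_1,T_2,Z$. The orbit of this character consists of the points $(\nu+\mu\abs{x}^2/2,\mu x_1,\mu x_2,\mu)$, and this parametrization by $(x,\mu,\nu)$ has Jacobian $\mu^2$. Hence the Plancherel formula of $G$ (cf.~\cite[Section 4.3]{CG}) gives, for some $c>0$ and every Borel function $m\geq0$,
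\begin{equation}\label{eq:planch}
\int m\,\dd\beta_\Lc=c\iint\Tr m\big(\dd\pi_{\mu,\nu}(\Lc)\big)\,\mu^2\,\dd\mu\,\dd\nu.
\end{equation}

{\bf2.} The operator $\dd\pi_{\mu,\nu}(\Lc)$ commutes with rotations. Let $\ell\geq1$ be an integer. On the functions which in polar coordinates have the form $u(r)e^{-i\ell\theta}$, it acts as
\[
-\partial_r^2-\frac1r\partial_r+\frac1{r^2}\Big(\ell-\frac{\nu r^2}2-\frac{\mu r^4}8\Big)^2+\kappa^2\Big(\nu+\frac{\mu r^2}2-\mu\Big)^2+\frac{\mu^2}{\kappa^2}(r^2+1).
\]
For $a,b>0$, set $\mu=\ell a$, $\nu=\ell a(1-b/2)$ and $r=b^{1/2}y$. After division by $\ell^2$, this operator is unitarily equivalent to the one associated with the quadratic form
\begin{equation}\label{eq:form}
\frac1{\ell^2b}\int\abs{u'}^2+\int U_{a,b}\abs{u}^2+\frac{\kappa^2a^2b^2}4\int(y^2-1)^2\abs{u}^2+\frac{a^2}{\kappa^2}\int(by^2+1)\abs{u}^2.
\end{equation}
Here the integrals refer to the measure $y\,\dd y$ on $\R_+$, and
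\[
U_{a,b}(y)=\frac1{by^2}\Big(1-\frac{ab}8\,y^2(4-2b+by^2)\Big)^2.
\]
Locally uniformly in $(a,b)$, we have
\begin{equation}\label{eq:U}
1+U_{a,b}(y)\asymp y^{-2}+y^6,\qquad\abs{\nabla_{a,b}U_{a,b}(y)}\leq C(1+U_{a,b}(y)).
\end{equation}
So the domain of~\eqref{eq:form} is independent of $(a,b)$ and compactly embedded in $L^2$. The lowest eigenvalue $E(a,b)$ is simple, as for every Sturm--Liouville operator of this kind. It is therefore real analytic in $(a,b)$, and its gradient is the gradient of the form~\eqref{eq:form} evaluated at the normalized eigenfunction (cf.~\cite[Chapter VII, \S\,4]{Kato}).

{\bf3.} Define
\[
E_\infty(a,b)=U_{a,b}(1)=\frac1b\Big(1-\frac{ab(4-b)}8\Big)^2.
\]
On the line $b=4$ we have $\partial_aE_\infty=0$ and $\partial_bE_\infty=a/4-1/16$. So $(1/4,4)$ is a critical point, with critical value $1/4$ and Hessian determinant $-1/16$. Fix a small closed disc $\Omega$ centred there, such that $E_\infty\geq1/5$ on $\Omega$, and such that $\nabla E_\infty$ does not vanish on $\partial\Omega$ and has winding number $-1$ along it.

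We claim that $E\to E_\infty$ in $C^1(\Omega)$ as $\kappa\to\infty$, uniformly for $\ell\geq\kappa^2$. All the estimates which follow are uniform on $\Omega$. Test~\eqref{eq:form} on a normalized bump function of width $(\kappa\ell)^{-1/2}$ centred at $y=1$. The first and third terms are $O(\kappa/\ell)$ and the fourth is $O(\kappa^{-2})$, so that $E\leq E_\infty+o(1)$.

Now let $u$ be the normalized eigenfunction, and $J=[1-\kappa^{-1/2},1+\kappa^{-1/2}]$. The third term of~\eqref{eq:form} is bounded, whence $\int_{\R_+\setminus J}\abs{u}^2=O(1/\kappa)$. Consequently,
\[
\int_JU_{a,b}\abs{u}^2=E_\infty+o(1),\qquad\int_J(\nabla_{a,b}U_{a,b})\abs{u}^2=\nabla E_\infty+o(1).
\]
All the terms of~\eqref{eq:form} are non-negative, and their sum is at most $E_\infty+o(1)$. Hence $E=E_\infty+o(1)$, while the first, third and fourth terms, as well as $\int_{\R_+\setminus J}U_{a,b}\abs{u}^2$, tend to $0$. The derivatives in $(a,b)$ of the first, third and fourth terms of the form are bounded by constant multiples of the same terms. Using~\eqref{eq:U} on $\R_+\setminus J$, we conclude that $\nabla E=\nabla E_\infty+o(1)$. This proves the claim.

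{\bf4.} Fix $\kappa$ so large that, for every $\ell\geq\kappa^2$, we have $E\geq1/6$ on $\Omega$, and $\nabla E$ does not vanish on $\partial\Omega$ and has winding number $-1$ along it. If the Hessian determinant of $E$ were positive at all its critical points in $\Omega$, the winding number would equal the number of these points. So there is a critical point $z_\ell$, interior to $\Omega$, where the determinant is non-positive.

Put $\lambda_\ell=\ell^2E(z_\ell)\geq\ell^2/6$. The map $(a,b)\mapsto(\mu,\nu)$ is a diffeomorphism near $\Omega$, and $\ell^2E(a,b)$ is an eigenvalue of $\dd\pi_{\mu,\nu}(\Lc)$. By~\eqref{eq:planch}, there is $c_\ell>0$ such that
\[
\beta_\Lc([\lambda_\ell-\eps,\lambda_\ell+\eps])\geq c_\ell\operatorname{Area}\big\{z\in\Omega\colon\abs{E(z)-E(z_\ell)}\leq\eps/\ell^2\big\}.
\]
The assertion follows from Lemma~\ref{lem:saddle}.
\end{proof}

\section{Appendix: Technical Lemmas}

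The first lemma uses the notation of Section~\ref{sec:CR}. We endow $G_s$ with the Haar measure for which the unit ball of $\abs{\,\cdot\,}_{s,*}$ has measure $1$.

\begin{lem}\label{lem:push}
There is $C>0$ with the following property. If $\abs{f}\leq e^{-3\abs{\,\cdot\,}_*}$ on $\widetilde G$, then for every $s\in[0,\infty]$ the density of $(\pi_s)_*f$ is bounded in modulus by $Ce^{-2\abs{\,\cdot\,}_{s,*}}$.
\end{lem}

\begin{proof}
Let $H=\ker\pi_s$, with its Haar measure normalized so that the density of $(\pi_s)_*f$ at $\pi_s(x)$ is $\int_Hf(xn)\,\dd n$. Define $\varphi(\pi_s(x))=\int_He^{-\abs{xn}_*}\,\dd n$. The density is bounded by $e^{-2\abs{\,\cdot\,}_{s,*}}\varphi$, so it suffices to bound $\varphi$. Conjugations preserve the Haar measure of $H$, because $\widetilde G$ is nilpotent. Hence, if $\abs{y}_*<1$,
\[
\varphi(\pi_s(xy))=\int_He^{-\abs{xny}_*}\,\dd n\geq e^{-1}\varphi(\pi_s(x)).
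\]
The points $\pi_s(y)$ fill the unit ball of $G_s$. Integrating over this ball gives $\varphi\leq e\int_{G_s}\varphi=e\int_{\widetilde G}e^{-\abs{\,\cdot\,}_*}$, which is finite and independent of $s$.
\end{proof}

\begin{lem}\label{lem:saddle}
Let $F$ be a real function of class $C^3$ near $0\in\R^2$. Assume that $F(0)=0$, that $\nabla F(0)=0$, and that the Hessian determinant of $F$ at $0$ is non-positive. Then, in every neighbourhood of $0$, the set $\{\abs{F}\leq\eps\}$ has area at least $c\,\eps\log(1/\eps)$ for some $c>0$ and all small $\eps>0$.
\end{lem}

\begin{proof}
The Hessian form vanishes on some line, which we take as the $x$-axis. Then $\abs{F(x,y)}\leq C(\abs{xy}+y^2+\abs{x}^3)$ near $0$. So $\abs{F}\leq3C\theta$ on the set where $\theta^{1/2}\leq x\leq\theta^{1/3}$ and $0\leq y\leq\theta/x$, for small $\theta>0$. This set has area $\frac16\theta\log(1/\theta)$.
\end{proof}

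\end{document}
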